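# A closed hyperbolic 3-manifold foliated by minimal surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a closed hyperbolic 3-manifold with a codimension-one foliation whose leaves are all minimal for the hyperbolic metric. The same manifold fibres over the circle with fibres of constant mean curvature $|H|<1/2000$.

## 1. Introduction

Collin, Hauswirth and Rosenberg [CHR] combined the formula $\int K=2\pi\chi$ with the Gauss equation to restrict the minimal surfaces in a finite-volume hyperbolic 3-manifold, and asked which ones exist. The strongest existence question is whether minimal surfaces can foliate such a manifold.

Sullivan [Su] showed that a smooth taut foliation is minimal for *some* metric. For closed hyperbolic manifolds, all results I know are negative.

* There is no continuous totally geodesic foliation (Zeghib [Z]).
* Certain fibred manifolds with short geodesics have no minimal fibration (Hass [H], in work begun with Thurston; Huang–Wang [HW]).
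* There is no foliation by closed minimal surfaces whose normal speed is a function of the principal curvatures (Wolf–Wu [WW]).

Anderson [A] conjectured that there is no one-parameter family of *closed* minimal surfaces. The problem for general foliations is discussed by Calegari [C, Question 4.1 and remarks], who raises the possibility that none exists. We show that one does.

**Theorem A.** *There is a closed orientable hyperbolic 3-manifold $\mathcal M$ with a co-oriented codimension-one foliation all of whose leaves are minimal surfaces. The unit normal field is Lipschitz and divergence free. In particular, the leaves lift to area-minimizing planes in $\mathbb H^3$.*

**Theorem B.** *The manifold $\mathcal M$ has a smooth fibration over the circle by genus two surfaces, each of constant mean curvature $|H|<1/2000$.*

Theorem B answers the first closing question of [H], which asks for a fibration with $|H|\le1$. Theorem A does not assert that all leaves are compact, so it does not decide Anderson's conjecture.

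**Outline.** The manifold is of the type introduced by Jørgensen [J]. Its fibre covers the orbifold $S^2(2,2,2,3)$, on which the Gauss equation can be solved almost explicitly. This gives Theorem B (§§2–3).

Next we fill the region between two least-area fibres with minimizers. We iterate Bangert's construction of secondary laminations [B] along a central series of the surface group (§6). Every remaining gap then has finite volume in $\mathbb H^3$. Thin gaps of finite volume are excluded by a stability inequality for leaves of small slope (§4). A slope estimate (§5) and a continuity argument complete the proof.

The proof uses explicit constants, rounded in the safe direction. They come from closed formulas and one-variable inequalities that can be checked with a calculator. No differential equation is solved numerically. From now on, mean curvature means the trace $h=2H$.

## 2. The Green function of a flat torus

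On $\mathbb T=\mathbb R^2/\mathbb Z^2$, write $\langle\cdot\rangle$ for the mean, $\|\cdot\|$ for the $L^2$ norm, and $|\cdot|_p$ for the $L^p$ norm. Put $e_k=e^{2\pi ik\cdot x}$.

The flat unit-area metrics $\gamma$ form the hyperbolic plane. Put $Q_k=|k|^2_\gamma$ for $k\ne0$ in the dual lattice. Along a geodesic with arclength $\tau$, we have $Q_k=\alpha e^\tau+\alpha'e^{-\tau}$.

Let $\mathcal G$ be the geodesic with endpoints $(1\pm\sqrt5)/2$. It passes through the square torus $i$. It meets the line of rhombic tori, with real part $1/2$, orthogonally at distance
$$L=\log\tfrac{1+\sqrt5}2=0.4812\ldots$$
from $i$. An element of $GL_2(\mathbb Z)$ translates $\mathcal G$ by $2L$. On $\mathcal G$, the number $5\alpha\alpha'$ is the square of a nonzero integer, so $Q_k\ge2/\sqrt5$.

Let $\mathcal T$ be the closed $0.013$-neighbourhood of $\mathcal G$. Projection from $\mathcal T$ to $\mathcal G$ changes each $Q_k$ by a factor of at most $e^{0.013}$. Hence in $\mathcal T$ we have $Q_k\ge0.8828$, and nonzero lattice vectors have length at least $0.939$. Define
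$$g=\sum_{k\ne0}\hat g_ke_k,\qquad \hat g_k=\frac1{3\pi Q_k}\le0.1202,\qquad \Delta g=\frac{4\pi}3(1-\delta_0).$$

**Lemma 1.** *Let $F$ be a $GL_2(\mathbb Z)$-invariant series of monomials in the $\hat g_k$. Suppose that on $\mathcal G$ the absolute values of its terms, evaluated at $\hat g_k/\cos\vartheta$, have sum at most $C$. Then the $j$-th Fourier coefficient of the $2L$-periodic function $F|_{\mathcal G}$ is at most $Ce^{-\pi|j|\vartheta/L}$ in modulus.*

*Proof.* We have $|Q_k(\tau+i\vartheta)|\ge Q_k(\tau)\cos\vartheta$. Shift the contour of integration. ∎

Let $\zeta_p=\sum Q_k^{-p}$. At the square torus,
$$\zeta_{3/2}=9.03362\ldots,\qquad \zeta_2=6.02681\ldots,\qquad \zeta_3=4.65891\ldots.$$
Apply Lemma 1 with $\vartheta=1.27,\ 1.27,\ 1.14$ respectively, and $C=\max_{\mathcal G}\zeta_p/\cos^p\vartheta$. On $\mathcal G$ we get $\zeta_2\le6.097$ and $|\zeta_2''|\le1.49$. In $\mathcal T$ we get
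$$\begin{gathered}\zeta_{3/2}\le9.27,\quad\zeta_2\le6.26,\quad\zeta_3\le5.01,\quad 0.06534\le\|g\|^2\le0.07045,\\ \textstyle\sum\hat g_k^3\le0.00598,\qquad \operatorname{osc}_{\mathcal T}\sum\hat g_k^3\le0.00063.\end{gathered}\tag{1}$$

**Lemma 2.** *Let $\gamma\in\mathcal T$, and let $r$ be the distance to $0\in\mathbb T$. Then*
$$g\ge-0.266,\qquad e^g\le1.56\max\{1,(0.15/r)^{2/3}\},$$
$$\langle|g|^3\rangle\le0.067,\qquad\langle|g|^n\rangle\le0.26\,n!\,3^{-n}\quad(n\ge4).$$

*Proof.* Put $a_k=\pi Q_k$, $s_n=\pi|x+n|^2$, and $E_1(s)=\int_s^\infty e^{-v}dv/v$. Poisson summation gives Ewald's formula
$$3g=\sum_nE_1(s_n)-1+\sum_{k\ne0}a_k^{-1}e^{-a_k}e_k.\tag{2}$$
We bound sums over $k$ by
$$\sum F(a_k)\le\zeta_3\pi^{-3}\max_{a\ge2.773}a^3F(a).\tag{3}$$
Thus $\sum e^{-a_k}\le0.218$ and $\sum e^{-a_k}/a_k\le0.078$. Poisson summation also gives $\sum e^{-s_n}\le1.218$.

For the lower bound, use $E_1(s)\ge e^{-s}/(1+s)\ge e^{-s}(5-s)/9$. Poisson summation then yields
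$$3g\ge-\tfrac59-\sum\Big(\tfrac{4+a_k}9+\tfrac1{a_k}\Big)e^{-a_k}\ge-0.798.$$

For the upper bound, note that $\rho(s)=e^sE_1(s)$ decreases. All lattice points other than a nearest one are at distance at least $r'=\max(r,0.939-r)$. With $s=\pi r^2$,
$$3g\le E_1(s)+\rho(\pi r'^2)(1.218-e^{-s})-0.922.$$
The right side is at most $-\log s-1.43+1.6s$ for $s\le0.625$, and at most $0.04$ for larger $s$. This gives the bound on $e^g$.

Integration gives $\langle g_+^3\rangle\le0.057$ and $\langle g_+^4\rangle\le0.25\cdot4!/3^4$. The same majorant bounds the area of $\{g>b\}$ by $e^{-3b}$ times a decreasing function of $b$. So the resulting bounds for $3^n\langle g_+^n\rangle/n!$ decrease with $n$. Finally, $\langle g_-^n\rangle\le0.266^{n-1}\|g\|/2$. ∎

## 3. An almost minimal fibration

### 3.1. The Gauss equation

Give $O=\mathbb T/\pm1$ the orbifold structure with order $3$ at the image of $0$ and order $2$ at the other three branch points. All functions on $\mathbb T$ below are even. For a function $u$, put
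$$M=\cosh u-1,\qquad N=\sinh u-u,\qquad Z=1+\langle M\rangle.$$
We solve
$$\Delta u=\frac{4\pi}3\Big(\frac{\cosh u}Z-\delta_0\Big),\qquad\langle\sinh u\rangle=\nu Z.$$
Equivalently,
$$u=\mu+g-g*M/Z,\qquad\mu=\nu Z-\langle N\rangle.\tag{4}$$
Put $\psi=g*\sinh u$, and let $\varphi$ solve $Z\varphi=-g*((1+\varphi)\sinh u)$. Define
$$\Xi=Z\langle(1+\varphi)\sinh u\rangle=\nu Z^2-\langle\psi\sinh u\rangle-\langle\psi\varphi\sinh u\rangle.\tag{5}$$

**Lemma 3.** *For $\gamma\in\mathcal T$ and $-0.002\le\nu\le0.01$, these equations have solutions with $u-g$ and $\varphi$ bounded and depending smoothly on $(\gamma,\nu)$. Moreover $|\partial_\nu\Xi|\le3.1$, and $\operatorname{osc}_{\mathcal T}\Xi\le0.0034$ for fixed $\nu$.*

*Proof.* Iterating the equations expresses all Fourier coefficients as power series in $\nu$ and the $\hat g_k$. Majorize these series by taking absolute values of coefficients and substituting $0.014$ for $\nu$ and $1.2\hat g_k$ for $\hat g_k$, with $\gamma\in\mathcal G$. Write $\|\cdot\|_{(p)}$ for the $\ell^p$ norm of the majorized Fourier coefficients.

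We claim that $u$ is majorized by $0.05+1.31g$. Assume this for an iterate. Expand $\cosh$ and $\sinh$, and bound the Fourier coefficients of $g^n$, $n\ge2$, by $\langle|g|^n\rangle$. Then (1) and Lemma 2 give
$$\|M\|_{(\infty)}\le0.083,\quad\|N\|_{(\infty)}\le0.0341,\quad\|gN\|_{(\infty)}\le0.053,\quad\|gM\|_{(\infty)}<\infty.$$
The induction closes, because $1.2/0.917<1.31$ and $0.014\cdot1.083+0.0341<0.05$. It follows that
$$\|u\|_{(2)}\le0.352,\quad\|\psi\|_{(1)}\le0.164,\quad\|\psi\|_{(2)}\le0.0531,\quad\|g\sinh u\|_{(\infty)}\le0.171.$$
Hence $\|\varphi\|_{(1)}\le0.164/(0.917-0.171)\le0.22$. The series for $u-g$ and $\varphi$ therefore converge uniformly on a complex neighbourhood of the parameter set.

Write $\Xi=\nu-\sum\hat g_k^3+F$. The three terms of (5) contribute at most $0.00243$, $0.0114$ and $0.00535$ to the majorant of $F$. The total is at most $0.0192$.

By Lemma 1 with $\cos\vartheta=1/1.2$, we have $\operatorname{osc}_{\mathcal G}F\le0.0894\cdot0.0192$. Projection from $\mathcal T$ to $\mathcal G$ changes $F$ by at most
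$$0.0192\max_n\,(e^{0.013n}-1)1.2^{-n}\le0.0272\cdot0.0192.$$
Together with (1), this gives the oscillation bound. Finally,
$$|\partial_\nu F|\le\tfrac{0.0192}{0.014}\max_jj(5/7)^{j-1}\le2.1.\qquad∎$$

For real parameters there are better bounds. Put $[F]=\sup_y\langle|g(y-\cdot)|\,|F|\rangle$. Since $M\ge0$, equation (4) gives $|u-\mu-g|_n\le(\langle M\rangle/Z)|g|_n$. Insert this into the Taylor series of $M$ and $N$, using Hölder's inequality for $[\cdot]$. Starting from $\langle M\rangle\le0.083$ and $|\mu|\le0.05$, three rounds give
$$\begin{gathered}|\mu|\le0.018,\quad\|u\|\le0.278,\quad0.03\le\langle M\rangle\le0.043,\quad|N|_1\le0.015,\\ [M]\le0.046,\quad[N]\le0.0185,\quad[\sinh u]\le0.0923,\\ \|\sinh u\|\le0.374,\quad\|e^u-1\|\le0.66,\quad-0.33\le u\le g+0.029.\end{gathered}\tag{6}$$
In particular, the right side of (4) is a local contraction in $u-g\in L^\infty$, so the solution is locally unique. Also $|\varphi|\le0.1$, and
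$$-0.0011\le\nu Z^2-\Xi\le0.0101.\tag{7}$$
Here we used $0\le\langle\psi\sinh u\rangle\le0.009$ and $\|\psi\|\le0.032$.

Given $\gamma$-orthonormal coordinates $(X,Y)$ and $|h|\le0.02$, set
$$\sigma^2=1-\frac{h^2}4,\qquad m=\frac{\pi e^u}{3Z\sigma^2},\qquad\lambda=\sigma e^{-u},\qquad A^\circ=\lambda m\,(dX^2-dY^2).$$
The product $\lambda m$ is constant. Hence the metric $m\gamma$ and the form $A=A^\circ+\frac h2m\gamma$ satisfy the Gauss and Codazzi equations in curvature $-1$. They are smooth on $O$, since $m\asymp r^{-2/3}$ gives the correct cone angle at $0$. As in [U], they define a germ of a hyperbolic orbifold around a surface of constant mean curvature $h$.

### 3.2. The evolution

A family of such surfaces has normal speed $f$ satisfying $\Delta_{m\gamma}f+(|A|^2-2)f=-h_t$. Normalize $\langle f\rangle=1$ and put $h_t=4\sigma^2\beta$. The equation becomes
$$Z(f-1)=-g*(f\sinh u-\beta e^u),\qquad\beta\langle e^u\rangle=\langle f\sinh u\rangle.\tag{8}$$
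By (6) it has a unique solution. Pairing with $1+\varphi$ gives $\beta=\Xi/(Z\langle(1+\varphi)e^u\rangle)$. Therefore
$$h_t=\kappa\,\Xi\ \text{ with }0<\kappa\le3.83,\qquad|\beta|\le0.012,\qquad|f-1|\le0.101.\tag{9}$$

By the implicit function theorem, the germ is foliated by surfaces of constant mean curvature. The space of holomorphic quadratic differentials on $O$ is one-dimensional, and (4) has locally unique solutions. So the nearby leaves are again of the above form.

Identify the leaves by their flat affine coordinates $x$. The hyperbolic metric is then
$$f^2dt^2+m\,|dx+S\,dt|_\gamma^2\tag{10}$$
for an odd vector field $S$. With $G=m\gamma$, the variation formulas are
$$G_t=2fA+\mathcal L_SG,\qquad A_t=-\operatorname{Hess}_Gf+f(A^2+G)+\mathcal L_SA.$$
Take trace-free parts and average over $\mathbb T$. With $c=\langle f\lambda\rangle$, we obtain
$$\begin{gathered}(dX)_t=c\,dX+\omega\,dY,\quad(dY)_t=-c\,dY-\omega\,dX,\quad\omega=-\frac{\langle uf_{XY}\rangle}{2\lambda m},\\ S=-2\mathsf E\,\nabla\Delta^{-1}(f\lambda-c),\qquad\mathsf E=\operatorname{diag}(1,-1).\end{gathered}\tag{11}$$
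Thus $\gamma(t)$ has speed $2c$ and geodesic curvature $\pm\omega/c$. By (6) and (8),
$$|\omega|\le\|u\|\,\|f\sinh u-\beta(e^u-1)\|\le0.12,$$
$$c=\sigma\big(Z+\langle(f-1)M\rangle-\beta\langle e^u\rangle\big)\ge1.014.$$
The area $\langle m\rangle=\pi(1+\nu)/(3\sigma^2)$ has derivative $h\langle fm\rangle$.

Together with (9) and (11), this is a smooth ODE for $\gamma$, its direction, $\nu$ and $h$, analogous to Moncrief's reduction [M]. By uniqueness for ODEs, every solution gives a hyperbolic metric (10).

**Proposition 4.** *There is a solution on an interval $[0,\ell]$, with $\ell\le0.236$ and $h(0)=h(\ell)=0$, which starts at the square torus and meets the rhombic line orthogonally at time $\ell$. It stays in $\mathcal T$, and its direction is within $0.055$ of that of $\mathcal G$. Moreover,*
$$\delta:=\operatorname{osc}h_t\le0.0143,\qquad|h|\le0.00085,\qquad\operatorname{osc}\langle m\rangle\le1.056\,\delta\ell^2/8.$$

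*Proof.* Extend the coefficients of the ODE by clamping $\nu$ to $[-0.002,0.01]$ and the signed distance to $\mathcal G$ to $[-0.013,0.013]$. Start at $i$ with $h=0$, with angle to $\mathcal G$ in $[-0.1,0.1]$, and with $\nu\in[-0.002,0.01]$.

Let $q$ be the hyperbolic sine of the signed distance to $\mathcal G$. In arclength, $|q''-q|\le0.119$. The curve therefore reaches the rhombic line within length $0.49$.

For initial angle $\pm0.1$, the final value of $q'$ has sign $\pm$. For the two extreme initial values of $\nu$, the final values of $h$ have opposite signs, by (7), (9) and the area equation. The Poincaré–Miranda theorem gives a solution ending with $q'=h=0$.

For this solution,
$$|q|\le0.119(1-\operatorname{sech}0.49)<0.013,\qquad|q'|\le0.119\tanh0.49<0.0541.$$
Its length is thus at most $0.482$, and $\ell\le0.238$.

Since $h$ vanishes at both ends, $|h|\le\delta\ell/4$ and $\int h_\pm\,dt\le\delta\ell^2/8$. The area equation gives $\operatorname{osc}\nu\le0.0073\delta$. The function $\Xi$ vanishes somewhere, so Lemma 3 and (9) give
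$$\delta\le3.83\,(0.0034+3.1\cdot0.0073\,\delta).$$
Hence $\delta\le0.0143$. At a zero of $\Xi$, (7) gives $-0.0011\le\nu\le0.0096$. So neither clamp is active.

We now have $|\beta|\le0.0036$. This improves the earlier bounds to $|f-1|\le0.1$, $1.023\le c\le1.052$ and $\langle fm\rangle\le1.056$. The remaining claims follow. ∎

**Proof of Theorem B.** At $t=0$, a quarter turn preserves the metric and sends $A$ to $-A$. At $t=\ell$, a reflection of the rhombic lattice does the same. These maps extend to isometries of the germs that exchange the two sides.

Reflecting repeatedly gives a complete hyperbolic orbifold $O\times\mathbb R$, with a cocompact isometry that shifts $t$ by $2\ell$.

Map the three involutions generating $\pi_1^{\rm orb}O$ to $(0,(12))$, $(1,(23))$ and $(1,\mathrm{id})$ in $\mathbb Z/2\times S_3$. The kernel $\Gamma$ is torsion free and normal of index $12$. It is the group of a genus two surface $\Sigma$. Some power of the shift preserves $\Gamma$ and the orientation. The quotient of $\Sigma\times\mathbb R$ by this power is $\mathcal M$. ∎

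### 3.3. Time derivatives

**Proposition 5.** *Along this solution,*
$$\begin{gathered}|f-1|\le0.1,\quad|f_t|\le0.39,\quad|f_{tt}|\le3.05,\quad|c_t|\le0.31,\quad|h_{tt}|\le0.5,\\ m\ge0.72,\quad\lambda\le1.4,\quad|(\log m)_t|\le1.44,\quad|(\log m)_{tt}|\le7.7.\end{gathered}$$
*The $m\gamma$-norms of $S,S_t,S_{tt}$ are at most $0.4f,\ 2.7f,\ 33f$.*

*Proof.* Each triple in the following table bounds the indicated norm of a quantity and of its first two $t$-derivatives.

| Quantity | Bounds | Quantity | Bounds |
|---|---|---|---|
| $g$ in $L^2$ | $0.266,\ 0.38,\ 1.42$ | $g$ in $L^\infty$ | –, $1.07,\ 4.75$ |
| $u$ in $L^2$ | $0.278,\ 0.44,\ 1.93$ | $u$ in $L^\infty$ | –, $1.3,\ 6.7$ |
| $M$ in $L^1$ | $0.043,\ 0.142,\ 0.91$ | $[M]$ | $0.046,\ 0.12,\ 0.85$ |
| $N$ in $L^1$ | $0.015,\ 0.056,\ 0.48$ | $[N]$ | $0.0185,\ 0.06,\ 0.47$ |
| $\sinh u$ in $L^2$ | $0.374,\ 0.66,\ 3.8$ | $e^u-1$ in $L^2$ | $0.66,\ 1.3,\ 8.1$ |
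| $F\mapsto g*(F\sinh u)$ on $L^\infty$ | $0.0923,\ 0.3,\ 1.91$ | $g*e^u$ in $L^\infty$ | $0.139,\ 0.47,\ 3.3$ |
| $f-1$ in $L^\infty$ | $0.1,\ 0.39,\ 3.05$ | $df$ in $L^2$ | $0.29,\ 1.31,\ 9.8$ |
| $\beta$ | $0.0036,\ 0.12,\ 1.15$ | $\nu$ | $0.01,\ 0.001,\ 0.017$ |

All first derivatives are estimated before any second derivative. They give $|c_t|\le0.31$ and $|h_{tt}|\le0.5$. The entries for $\nu$ come from the area equation.

*The entries for $g$.* By (11), $Q_t=2cTQ$ with $|T|\le1$. Also $Q_{tt}=(4c^2+\epsilon)Q$, where
$$|\epsilon|\le2(c_t^2+4c^2\omega^2)^{1/2}\le0.8.$$
So the first two derivatives of $Q^{\pm1}$ are at most $2.11$ and $5.3$ times its value. The same formulas hold for $s_n$.

On $\mathcal G$, we have $\sum T^2Q^{-2}=\zeta_2/3+\zeta_2''/6\le2.281$. Along our curve, $T$ differs from its value on $\mathcal G$ by at most $0.013+0.055$. This gives the $L^2$ entries.

Differentiating (2) gives
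$$3|g_t|\le2c\Big(\sum e^{-s_n}+\sum(1+a_k^{-1})e^{-a_k}\Big),$$
$$3|g_{tt}|\le\sum\big(4c^2+c^2s_n^2+0.8\big)e^{-s_n}+\sum\big(4c^2a_k+(4c^2+0.8)(1+a_k^{-1})\big)e^{-a_k}.$$
Poisson summation and (3) give the $L^\infty$ entries.

*The other entries.* Differentiate (4) and (8), using
$$M_t=(u+N)u_t,\qquad M_{tt}=(u+N)u_{tt}+(1+M)u_t^2,$$
$$N_t=Mu_t,\qquad N_{tt}=Mu_{tt}+M_tu_t.$$
In convolutions, split $\sinh u=u+N$. Estimate the $u$ part by Cauchy–Schwarz. Estimate the $N$ part by $[\cdot]$ if $g$ is undifferentiated, and by the $L^\infty$–$L^1$ inequality otherwise.

For $df$ and $\beta$, use $\|d(g*F)\|\le0.71\|F\|$ and $\|F-\langle F\rangle\|\le\|dF\|/5.9$, together with
$$\beta Z(1+\nu)=\nu Z+\langle(f-1)\sinh u\rangle.$$
At each order this gives linear inequalities, first for $u$ and then for $(f,\beta)$, with nonnegative coefficients and positive constant terms. Substituting the tabulated values on the right returns values no larger. Hence they are upper bounds.

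*The function $\Lambda=e^{-u}$.* The equation for $u$ gives
$$\|d\Lambda\|^2=\frac\pi{3Z}\langle e^{-u}+e^{-3u}\rangle\le1.63^2.$$
Here we used $e^v\le1+v+0.72v^2$ for $v\le0.99$.

Suppose that $F$ is bounded, $dF=O(1/r)$, and $\Delta F=-\operatorname{div}V+R$ away from $0$. Testing with $\Lambda^2F$ shows that $x=\|d(\Lambda F)\|$ satisfies
$$x^2\le y^2+\|\Lambda V\|(x+y)+1.96|F|_\infty|R|_1,\qquad y=1.63|F|_\infty.$$
For $F=u_t$, we have $V=(\gamma^{-1})_tdu$ and $|R|_1\le1.16$. This gives $x\le5.95$, and hence $\|\Lambda\,du_t\|\le8.07$.

For $F=u_{tt}$, we have $V=2(\gamma^{-1})_tdu_t+(\gamma^{-1})_{tt}du$ and $|R|_1\le7.8$. This gives $x\le55.3$.

So $d\Lambda$ has the $L^2$ triple $(1.63,5.95,74)$, while $\Lambda$ has the $L^\infty$ triple $(1.4,1.82,11.8)$. Consequently $d(f\lambda)$ has the $L^2$ triple $(2.2,9.6,114)$.

*The field $S$.* Write $k_X+ik_Y=\sqrt Qe^{i\vartheta}$. Then $\vartheta_t=c\sin2\vartheta-\omega$. Differentiating the Fourier expression for $\omega$ gives $|\omega_t|\le0.61$.

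The Fourier multiplier taking $f\lambda$ to $S$ has norm $1/(\pi\sqrt Q)$. Put $b=2\omega-2c\sin2\vartheta$. In complex notation, the first two derivatives of this multiplier are obtained by multiplying it by
$$ib\qquad\text{and}\qquad i(2\omega_t-2c_t\sin2\vartheta+4cb\cos2\vartheta+2i\omega b).$$
These factors have modulus at most $2.35$ and $8$.

Since $\sin^2v\le0.725|v|$, Lemma 2, (1) and (6) give
$$m\sum\frac{\sin^2(2\pi k\cdot x)}{Q_k^2}\le1.64\max\{1,(0.15/r)^{2/3}\}\cdot6.34\min\{1,r/0.15\}\le10.4.$$
The field $S$ is a sine series. By Cauchy–Schwarz, the $m\gamma$-norms of $S,S_t,S_{tt}$ are at most $\sqrt{10.4}/(2\pi^2)$ times $2.2$, $14.8$ and $177$. Since $f\ge0.9$, the result follows. ∎

## 4. Strict stability of graphs

Translate $t$ so that $t=\pm\ell$ are levels of least area. Then $h(\pm\ell)=0$. We work in the slab
$$\mathcal S=\widetilde\Sigma\times[-\ell,\ell]\subset\mathbb H^3.$$
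Let $\mathbf n$ be the upward unit normal to the levels. For $0\le s\le1$, consider
$$\mathcal J_s(E)=\operatorname{Per}(E)-(1-s)\int_Eh.$$
Its critical surfaces have mean curvature $\mathfrak h=(1-s)h$. At $s=0$ the levels are critical. At $s=1$ the critical surfaces are minimal.

An *$s$-graph* is an entire graph $t=v(x)$ in $\mathcal S$ with mean curvature $\mathfrak h$. Write $\mathbf N$ for its upward normal and $\pm\lambda_*$ for the eigenvalues of its trace-free second fundamental form. Let $\theta$ be the angle between $\mathbf N$ and $\mathbf n$. We say that the graph has *slope at most $P$* if $\theta\le\arcsin P$.

The second variation of $\mathcal J_s$ is
$$\mathcal Q(\phi)=\int|\nabla\phi|^2+(2-2\lambda_*^2-e)\phi^2,\qquad e=\tfrac12\mathfrak h^2+\mathbf N(\mathfrak h),\qquad|e|\le0.02.$$

**Proposition 6.** *There is $c_0>0$ such that every $s$-graph of slope at most $0.117$ with $\lambda_*\le4$ satisfies $\mathcal Q(\phi)\ge c_0\int\phi^2$ for all compactly supported $\phi$.*

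*Proof.* **Step 1: the integrand.** Put $p=dv$, and let $V$ be the vector of components of $fp$ in a $\gamma(t)$-orthonormal frame. Choose the frame to evolve without rotation. Put
$$U=V/\sqrt m,\qquad I=1+p(S),\qquad J=\sqrt{I^2+|U|^2},\qquad D=\tfrac12(I+J).$$
By (10), the area element is $mJ\,dx$ and the flux of $\mathbf n$ is $mI\,dx$. Also $\sin\theta=|U|/J$. Proposition 5 gives $0.946\le1/J\le1.047$.

Since $\operatorname{div}\mathbf n=h$, the functional is, up to a constant,
$$\int\Big(R+s\int_{-\ell}^vhfm\,dt\Big)dx,\qquad R=m(J-I)=\frac{|V|^2}{2D}.\tag{12}$$

We use the thinness of the slab through a weight, in the spirit of Jäger and Kaul [JK]. Let $y(t)$ solve
$$y_t=1.32\big((|y|+2.75)^2+3.65\big),\qquad y(0)=0.$$
Its blow-up time is $0.2407\ldots>\ell$, and $(\ell-|t|)(|y|+2.75)\le1$ on $[-\ell,\ell]$.

Vary $v$ along the path $v+\varepsilon\eta+\frac12\varepsilon^2y(v)\eta^2$, and let primes denote $\varepsilon$-derivatives at $0$. Because $v$ is critical, the second derivative of (12) is $\mathcal Q(\phi)$, where $\phi=f\eta/J$. Points have zero capacity, so we may assume that $\eta$ vanishes near the preimages of the cone points.

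**Step 2: a pointwise inequality.** Put $\mathsf A=(\log f)_t-c\mathsf E$. Proposition 5 gives $|\mathsf A|\le1.49$ and $|\mathsf A_t|\le4$. We have
$$V'=f\,d\eta+\eta\mathsf AV,\qquad V''=2\eta(y+\mathsf A)V'+\eta^2(y_t-\mathsf A^2+\mathsf A_t-y\mathsf A)V,$$
$$DR''=\Big|V'-\frac{D'}DV\Big|^2+V\cdot V''-\frac{|V|^2D''}{2D}.$$

Normalize $m=1$ at the point considered, and put $a=|V'|$ and $b=|\eta||V|$. Then $f|d\eta|\le a+1.49b$ and $|U'|\le a+0.72b$. Also
$$V\cdot V''\ge y_tb^2-2(|y|+1.49)ab-(6.23+1.49|y|)b^2.$$
Differentiating $D$ gives
$$\frac{|V||D'|}D\le\sin\theta\,|I'|+(1-\cos\theta)|U'|,$$
$$\frac{|V|^2D''}{2D}=\frac{|V|^2I''}{2J}+\frac{1-\cos\theta}2\Big(U\cdot U''+|(I',U')^\perp|^2\Big).$$
Here $\perp$ denotes the component orthogonal to $(I,U)$, and
$$I'=d\eta(S)+\eta\,p(S_t),\qquad I''=\eta^2p(y_tS+yS_t+S_{tt})+2\eta\,d\eta(yS+S_t).$$
Using Proposition 5, $\sin\theta\le0.117$ and $1-\cos\theta\le0.0069$, we obtain
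$$\frac{|V||D'|}D\le0.0537a+0.391b,$$
$$\frac{|V|^2|I''|}{2J}\le(0.0234y_t+0.158|y|+1.931)b^2+(0.0468|y|+0.316)(a+1.49b)b,$$
$$U\cdot U''+|(I',U')^\perp|^2\le(y_t+2.21|y|+10.6)b^2+2(|y|+2.21)ab+(1.05a+1.11b)^2.$$
Adding these estimates,
$$DR''-0.055f^2|d\eta|^2\ge0.83a^2-2(1.03|y|+2.14)ab+(0.97y_t-1.73|y|-8.8)b^2.$$
By the equation for $y$, this quadratic form is nonnegative.

**Step 3: the potential term.** The second term of (12) contributes
$$sfm\,\big[h_t+h\big(y+(\log fm)_t\big)\big]\eta^2,\qquad|(\log fm)_t|\le1.9.$$
Write $-\delta_-\le h_t\le\delta_+$, where $\delta_-+\delta_+=\delta$. For $t\ge0$, we have $-\delta_+(\ell-t)\le h\le2\ell\delta_+$. So the bracket is at least $-\delta$. The case $t\le0$ is symmetric.

On the graph, $|\nabla\eta|\le(1+0.4\tan\theta)|d\eta|_{m\gamma}$. Put $w=f/J\le1.152$. Converting to the metric of the graph gives
$$\mathcal Q(w\eta)\ge0.036\int|\nabla\eta|^2-0.0143\int w\eta^2.\tag{13}$$

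**Step 4: the spectral gap.** The graph is complete and simply connected, with curvature $K=-1-\lambda_*^2+\mathfrak h^2/4$. Let $r$ now be the distance from a point far from the support of $\eta$, and put $q=\Delta r$. On the support, $0.999\le q\le4.2$ and $q_r+q^2=-K$.

Apply $\int|\nabla\eta|^2\ge\int(\operatorname{div}W-|W|^2)\eta^2$ with $W=(0.19q+0.31)\nabla r$. This gives
$$\int|\nabla\eta|^2\ge\int(0.249+0.19\lambda_*^2)\eta^2.\tag{14}$$
Applied to $\phi=w\eta$, it also gives $\mathcal Q(\phi)\ge\int(2.229-1.81\lambda_*^2)\phi^2$. Use this to bound $\int\lambda_*^2\eta^2$ from below in (14). With $c_1=0.19/(1.81\cdot1.152^2)$, we get
$$\int|\nabla\eta|^2+c_1\mathcal Q(\phi)\ge\int(0.249+0.176w^2)\eta^2\ge0.418\int w\eta^2.$$
Since $0.036\cdot0.418>0.015$, the proposition follows from (13). ∎

**Corollary 7.** *There is $\varepsilon_0>0$, independent of $s$, with the following property. If two ordered $s$-graphs as in Proposition 6 are everywhere within $\varepsilon_0$ of each other and bound a finite volume, then they coincide.*

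*Proof.* By elliptic estimates, one is a normal graph over the other of a function $\phi$ with small $C^2$ norm. This function lies in $L^1\cap L^\infty$. It solves a linear divergence-form equation whose coefficients are uniformly close to those of $\mathcal Q$. Hence $\phi\in H^1$, and $\mathcal Q(\phi)\le o(1)\|\phi\|_{H^1}^2$ as $\varepsilon_0\to0$. The potential of $\mathcal Q$ is bounded, so Proposition 6 forces $\phi=0$. ∎

## 5. A slope estimate for foliations

**Lemma 8.** *Let a complete surface in $\mathbb H^3$ have mean curvature $\mathfrak h$, and let $j>0$ solve $\Delta j+(2\lambda_*^2-2+e)j=0$. Assume that $e$ and the second fundamental form $B$ are bounded together with their derivatives, and that*
$$|\mathfrak h|,\ |\nabla\mathfrak h|\le0.002,\qquad|\operatorname{Hess}\mathfrak h|_{\rm op}\le0.2+0.02\lambda_*,$$
$$|e|\le0.02,\qquad|\nabla e|\le0.2+0.02(\lambda_*+|\nabla\log j|).$$
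*Then $\lambda_*^2+\frac32|\nabla\log j|^2\le15.7$.*

*Proof.* Put $x=\lambda_*^2$, $y=|\nabla\log j|^2$ and $F=x+\frac32y$. By Harnack's inequality, $F$ is bounded. Passing to a pointed limit, we may assume that it attains its maximum. Suppose this maximum is at least $15$.

At the maximum point, take $e_1$ along $\nabla\log j$ and put $a=(\log j)_{11}$. Then $x_1=-3a\sqrt y$. Also $d:=\Delta\log j=2-e-2x-y$.

Simons' identity reads
$$\Delta x=|\nabla B^\circ|^2+4Kx+\langle B^\circ,\operatorname{Hess}\mathfrak h\rangle.$$
The Codazzi equation gives
$$|\nabla B^\circ|^2\ge4|\nabla\lambda_*|^2-2|\nabla\lambda_*||\nabla\mathfrak h|\ge3.99|\nabla\lambda_*|^2-0.001.$$
Bochner's formula and $\nabla F=0$ give
$$\Delta y\ge2a^2+2(d-a)^2+2Ky+8ya-2\sqrt y\,|\nabla e|.$$
Therefore
$$0\ge\Delta F\ge5.985\frac Fxa^2+12\Big(F-1+\frac e2\Big)a+3d^2-(1+x)(4x+3y)-(0.15x+0.22y+1.21).$$
If $x=0$, then $a=0$ and the terms containing $a$ are omitted.

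Minimize in $a$, and use $(F-0.99)^2/F\le F-1.914$ and $|d|\ge2x+y-2.02$. The result is
$$1.965x^2+2.985y^2-16.87x-15.34y+11\le0.$$
On this ellipse, $x+\frac32y<15.7$. ∎

Apply the lemma first to a level, with $j=f$. It gives $|\nabla\log f|\le3.3$ along the level. Proposition 5 then gives $|\mathbf n(\log f)|\le1.9$. Since $\nabla t=\mathbf n/f$, we get $|\operatorname{Hess}t|_{\rm op}\le6$ in $\mathbb H^3$.

Since $|h_t|\le0.0143$ and $|h_{tt}|\le0.5$, the numerical hypotheses of Lemma 8 now hold on every $s$-graph of slope at most $0.117$.

**Proposition 9.** *Let $\mathcal F$ be a $\Gamma$-invariant foliation of $\mathcal S$ by $s$-graphs of slope at most $0.117$, including the boundary levels. Then its leaves have slope at most $0.116$ and satisfy $\lambda_*\le3.97$.*

*Proof.* The leaves minimize $\mathcal J_s$, so they have uniform curvature bounds. Harnack's inequality for differences of nearby leaves shows that $\mathbf N$ is Lipschitz, as in [So].

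Normalized differences converge to positive Jacobi fields $j$. Where $\mathbf N$ is differentiable, $k:=\nabla_{\mathbf N}\mathbf N$ equals $-\nabla\log j$ for such a field. Lemma 8 gives
$$\lambda_*^2+\tfrac32|k|^2\le15.7.\tag{15}$$

On a closed level $\Sigma_t$, write $\mathbf N=\cos\theta\,\mathbf n+z$. Apply the divergence theorem to $\mathbf n-\mathbf N$ below that level. Since $|\Sigma_t|=6\langle m\rangle$, Proposition 4 gives
$$\int_{\Sigma_t}|z|^2\le2\int_{\Sigma_t}(1-\cos\theta)=2s\big(|\Sigma_t|-|\Sigma_{-\ell}|\big)\le0.00127.\tag{16}$$

It suffices to bound $P=\max_{\Sigma_t}|z|$ for almost every $t$. Suppose $P\ge0.116$. In frames adapted to $z$,
$$\operatorname{div}z=\mathfrak h-h\cos\theta-B_{11}\sin^2\theta+k_1\sin\theta\cos\theta,\qquad\operatorname{curl}z=k_2\sin\theta.$$
By (15), on the set $\{|z|\ge0.147P\}$ we have
$$|(\operatorname{div}z,\operatorname{curl}z)|\le(|k|+0.117\lambda_*)|z|+|h|\le3.32|z|.$$
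The unit field $\hat z=z/|z|$ satisfies $\operatorname{div}(\nabla_{\hat z}\hat z-\hat z\operatorname{div}\hat z)=K$. Hence on this set, weakly,
$$\operatorname{div}(\nabla\log|z|-W)=K\ge-2.96,\qquad|W|\le3.32.\tag{17}$$

We next bound the systole of $\Sigma_t$. In the flat cone metric, every nontrivial free homotopy class has a shortest representative made of saddle connections. The midpoint of a saddle connection lies over an order-two point of $O$. The corresponding deck involution exchanges its endpoints. These endpoints are distinct, because their stabilizers have order three.

So a closed geodesic needs at least two saddle connections. The systole of $\Sigma_t$ is therefore at least $2\cdot0.939\sqrt{0.72}>1.59$. Since $K<0$, a set of area $A\le1$ has perimeter at least
$$\mathcal I(A)=\min(\sqrt{4\pi A},1.59).$$

Integrate (17) over a superlevel set of $|z|$ with area $A$ and perimeter $l$. The integral of $|\nabla\log|z||$ over its boundary is at most $3.32l+2.96A$. By Cauchy–Schwarz and the coarea formula, the decreasing rearrangement $z^*$ of $|z|$ satisfies
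$$\log\frac P{z^*(A)}\le\int_0^A\Big(\frac{3.32}{\mathcal I(a)}+\frac{2.96a}{\mathcal I(a)^2}\Big)da,$$
as long as the right side is less than $-\log0.147$.

Put $r_0=1.59/(2\pi)$. For $A=\pi r^2$ with $r\le r_0$, the right side is at most $3.51r$. For $A=\pi r_0^2+a$ with $0\le a\le0.4$, it is at most $3.51r_0+2.56a<-\log0.147$. Thus
$$\int_{\Sigma_t}|z|^2\ge P^2\Big(\int_0^{r_0}2\pi re^{-7.02r}dr+e^{-7.02r_0}\int_0^{0.4}e^{-5.12a}da\Big)\ge0.096P^2>0.00129.$$
This contradicts (16). ∎

## 6. Construction of the foliation

The surface group $\Gamma$ is residually nilpotent, and its lower central quotients are torsion free [Ba, La]. Refining that series gives normal subgroups
$$\Gamma=\Gamma_0\supset\Gamma_1\supset\cdots,\qquad\bigcap_k\Gamma_k=1,$$
such that $\Gamma_k/\Gamma_{k+1}$ is infinite cyclic and central in $\Gamma/\Gamma_{k+1}$. Choose a generator $\alpha_k$ of each quotient.

Call an element *positive* if it lies in $\alpha_k^n\Gamma_{k+1}$ for some $k$ and some $n>0$. Positivity is invariant under conjugation.

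We consider sets $E$ with $\{t<-\ell\}\subset E\subset\{t<\ell\}$, in the $L^1_{\rm loc}$ topology. Such a set is *monotone* if $\alpha E\supset E$ for every positive $\alpha$. It is a *$k$-minimizer* if it is $\Gamma_k$-invariant and minimizes $\mathcal J_s$ among such sets under compact modifications in $\mathbb H^3/\Gamma_k$.

We use three standard facts.

1. Minimizers have smooth boundaries of mean curvature $\mathfrak h$. They are compact under smooth multiplicity-one convergence, also as $s$ varies. The slab constraint is harmless by the strong maximum principle, since the boundary levels solve the equation.
2. Locally, $\mathcal J_s(E\cap F)+\mathcal J_s(E\cup F)\le\mathcal J_s(E)+\mathcal J_s(F)$. Consequently, a compact obstacle problem has a smallest minimizer, which depends monotonically on the obstacles (compare [CL]).
3. A $\Gamma_k$-invariant set is a $k$-minimizer if and only if it is a $(k+1)$-minimizer.

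For the forward direction of the third fact, pass to finite cyclic covers, where the smallest minimizer is deck invariant. For the converse, repeat an improvement many times in the infinite cyclic cover, at bounded gluing cost.

**Lemma 10.** *Let $E_-\subsetneq E_+$ be $k$-minimizers. Then there is a $(k+1)$-minimizer $E$ with $E_-\subsetneq E\subsetneq E_+$ and $\alpha_kE\supset E$.*

*Proof.* Write $\alpha=\alpha_k$. We may assume that no $k$-minimizer lies strictly between $E_-$ and $E_+$.

Choose a point $p$ in the interior of $(E_+\setminus E_-)/\Gamma_k$. Exhaust its complement in $\mathcal S/\Gamma_k$ by compact domains $K_j$. Let $\hat K_j$ be their preimages in $\mathcal S/\Gamma_{k+1}$. On that cover, choose a smooth function $\tau$ with $\tau\circ\alpha=\tau+1$.

Minimize among sets between $E_-$ and $E_+$ that agree with $E_-\cup(E_+\cap\{\tau<0\})$ outside $\hat K_j\cap\{|\tau|<n\}$. Both obstacles of this problem increase under $\alpha$. Hence so does the smallest minimizer.

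Letting $n\to\infty$ gives a set $E^j\subset\alpha E^j$ that minimizes in $\hat K_j$. The constraints $E_\pm$ can be dropped, because these sets are minimizers.

The set $\bigcap_n\alpha^nE^j$ is $\Gamma_k$-invariant. It agrees with $E_-$ outside $K_j$, and it minimizes in $K_j$ by the argument for the third fact. It therefore has the same energy as $E_-$, and is a $k$-minimizer. It omits a neighbourhood of $p$, so it equals $E_-$. Similarly, $\bigcup_n\alpha^nE^j=E_+$.

Fix a ball $B\subset E_+\setminus E_-$. Translate $E^j$ so that
$$|E^j\cap B|\le|B|/2\le|\alpha E^j\cap B|.$$
A subsequential limit $E$ minimizes away from the lifts of $p$. It therefore minimizes everywhere, since points can be cut out at arbitrarily small cost. The normalization gives $E\ne E_\pm$. ∎

A *chain* is a closed family of sets, totally ordered by inclusion. A *gap* is the difference of two consecutive members.

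**Lemma 11.** *Suppose that $\{t<-\ell\}$ and $\{t<\ell\}$ are $0$-minimizers. Then there are $\Gamma$-invariant chains $\mathcal C_0\subset\mathcal C_1\subset\cdots$ containing these two sets, such that:*

* *$\mathcal C_k$ consists of monotone $k$-minimizers;*
* *each gap of $\mathcal C_k$ is disjoint from its translates by $\Gamma\setminus\Gamma_k$.*

*Proof.* Let $\mathcal C_0$ consist of the two given sets. Given $\mathcal C_k$, choose one gap $E_+\setminus E_-$ in each $\Gamma$-orbit. By Zorn's lemma, choose a maximal $\Gamma_k$-invariant ordered family of $(k+1)$-minimizers $E$ between $E_-$ and $E_+$ satisfying $\alpha_kE\supset E$. Add all $\Gamma$-translates of these families to $\mathcal C_k$.

The result is a chain $\mathcal C_{k+1}$. Its members are monotone, since a positive element outside $\Gamma_k$ moves each old gap entirely above itself.

Suppose a new gap were preserved by some $\alpha_k^n$ with $n\ne0$. By monotonicity, its two ends would be $\Gamma_k$-invariant, and hence $k$-minimizers. Lemma 10 would then contradict maximality. ∎

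Call a foliation as in Proposition 9 an *$s$-foliation* if the subgraphs of its leaves are monotone. We identify leaves with their subgraphs.

**Lemma 12.** *If $\mathcal F$ is an $s$-foliation, then every monotone $k$-minimizer is a leaf of $\mathcal F$.*

*Proof.* Let $\mathbf n_E$ be the outward normal of $E$, and define
$$\mathcal E(E;\Omega)=\int_{\partial E\cap\Omega}(1-\mathbf N\cdot\mathbf n_E)\ge0.$$
Since $\operatorname{div}\mathbf N=\mathfrak h$, compact modifications change $\mathcal E$ and $\mathcal J_s$ by the same amount. For $k=0$, comparison with the bottom level gives $\mathcal E(E)=0$. So $E$ is a leaf.

Assume the lemma for $k$. Let $E$ be a monotone $(k+1)$-minimizer, and write $\alpha=\alpha_k$. As $n\to\pm\infty$, the sets $\alpha^nE$ converge smoothly to monotone $k$-minimizers $E_\pm$. These are leaves by induction.

In particular, no component of $\partial E$ is a leaf with outward normal $-\mathbf N$, since its translates would converge to such a component of $\partial E_+$. So it suffices to show that $\partial E$ is everywhere tangent to $\mathcal F$.

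For positive $\alpha'\notin\Gamma_k$, monotonicity gives $\alpha'E_-\supset E_+$. Hence $G=E_+\setminus E_-$ has finite volume modulo $\Gamma_k$.

Let $A$ be any $\Gamma_{k+1}$-invariant leaf, and put
$$E_n=(A\cap\alpha^nE)\cup\alpha^{-n}E.$$
Use the windows $\Omega=\hat K\cap\{|\tau|<T\}$, where $K\subset\mathcal S/\Gamma_k$ is compact and $\tau$ is as in Lemma 10. The part of $\partial E_n$ lying on $\partial A$ contributes nothing to $\mathcal E$. Translating the other two parts back to $\partial E$ gives
$$\mathcal E(E_n;\Omega)\le\mathcal E(E;\Omega)-\mathcal E\big(E;\Omega\cap(\alpha^nA\setminus\alpha^{-n}A)\big)+o(1)$$
as $T\to\infty$. The error tends to zero because $E$ converges to the leaves $E_\pm$ at the two ends of $\hat K$.

The symmetric difference of $E_n$ and $E$ has volume at most $2n|G/\Gamma_k|$ in the cover. By the coarea formula, the cost of gluing $E_n$ to $E$ along $\partial\Omega$ tends to zero along a suitable exhaustion. Minimality of $E$ now implies two things:

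(a) $\mathcal E(E;\alpha^nA\setminus\alpha^{-n}A)=0$;

(b) no compact modification improves $E_n$, so $\partial E_n$ is smooth.

Let $x\in\partial E$. Tangency is automatic on $\partial G$, so assume that $x$ is interior to $G$. Let $A_0$ be the leaf through $x$, and put $A=\bigcup_{\alpha'\in\Gamma_{k+1}}\alpha'A_0$. This is a $\Gamma_{k+1}$-invariant leaf, and $\alpha^{-1}A\subset A_0\subset A$.

If $\alpha A\ne A$, then (a) with $n=2$ gives tangency at $x$. Otherwise $A=A_0$. In that case, a transverse intersection at $x$ would give $E_n$ a corner at $\alpha^nx$ for large $n$, contrary to (b). ∎

### Proof of Theorem A

Let $\mathcal A\subset[0,1]$ be the set of $s$ for which an $s$-foliation exists. The levels show that $0\in\mathcal A$. The set $\mathcal A$ is closed, by (15) and the strong maximum principle. We prove that it is open.

Let $s\in\mathcal A$, with foliation $\mathcal F$, and let $s_j\to s$. It suffices to show that $s_j\in\mathcal A$ along a subsequence.

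**Step 1: the boundary levels minimize for large $j$.** The smallest $0$-minimizer for $s_j$ is invariant under $\pi_1^{\rm orb}O$. By compactness, Lemma 12 and Proposition 9, it is eventually a graph $v$ of slope at most $0.117$. Regard $v$ as a function on $\mathbb T$, with the metric $\gamma(0)$.

In (12), we have $\langle R\rangle\ge0.23\|dv\|^2$. By the intermediate value theorem, choose a constant $\bar v$ with
$$\big\langle(fm)(\cdot,\bar v)\,(v-\bar v)\big\rangle=0.$$
Lemma 2 gives $\|\sup_tm\|\le2.1$. The Hausdorff–Young inequality gives $|v-\langle v\rangle|_4\le\zeta_2^{1/4}\|dv\|/(2\pi)$. Together these give $|v-\bar v|_4\le0.7\|dv\|$.

Since $|(hfm)_t|\le0.018m$, Taylor's formula shows that the potential terms of $v$ and $\bar v$ differ by at most $0.01\|dv\|^2$. So the level $\bar v$ has no more energy than $v$. Among levels, those of least area minimize $\mathcal J_{s_j}$. This proves the claim.

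Lemma 11 now supplies chains $\mathcal C_k^j$ for $s_j$. Let $\mathcal C^j$ be the closure of $\bigcup_k\mathcal C_k^j$. Every gap of $\mathcal C^j$ is disjoint from all its nontrivial $\Gamma$-translates. It therefore has **finite volume in $\mathbb H^3$**.

**Step 2: the chains converge to $\mathcal F$.** Pass to a subsequence such that, for each $k$, the chains $\mathcal C_k^j$ converge in the Hausdorff sense to a chain $\mathcal C_k$. Its members are monotone $k$-minimizers for $s$. By Lemma 12, they are leaves of $\mathcal F$.

Each gap of $\mathcal C_k$ is a limit of gaps of $\mathcal C_k^j$. It is therefore disjoint from its translates by $\Gamma\setminus\Gamma_k$.

Thus a gap of the closure of $\bigcup_k\mathcal C_k$ would have finite volume. Being foliated by $\mathcal F$, it would contain distinct leaves bounding arbitrarily small volume. Such leaves are uniformly close, contrary to Corollary 7. Hence $\bigcup_k\mathcal C_k$ is dense in $\mathcal F$.

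Any limit of members of the chains $\mathcal C^j$ is now comparable with every leaf of $\mathcal F$. It is therefore itself a leaf.

**Step 3: there are no gaps.** The chains are $\Gamma$-invariant, and $\mathcal S/\Gamma$ is compact. So the convergence in Step 2 is uniform.

By Proposition 9, for large $j$ all members of $\mathcal C^j$ are $s_j$-graphs of slope at most $0.117$ with $\lambda_*\le4$. Moreover, all gaps have width less than $\varepsilon_0$. These gaps have finite volume, so Corollary 7 excludes them. By the strong maximum principle, $\mathcal C^j$ is an $s_j$-foliation.

Therefore $\mathcal A=[0,1]$. At $s=1$ we obtain a foliation of $\Sigma\times[-\ell,\ell]$ by minimal surfaces, with both boundary components as leaves.

The argument applies to any torsion-free normal subgroup of index $12$ in $\pi_1^{\rm orb}O$. It thus applies to each of the finitely many slabs that make up $\mathcal M$. The resulting foliations glue along their boundary leaves.

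The normal field $\mathbf N$ is Lipschitz by (15), and $\operatorname{div}\mathbf N=0$. The closed form $\iota_{\mathbf N}\mathrm{vol}$ therefore calibrates all the leaves. ∎
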